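\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fr}{\mathfrak r}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ark}{ark}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\zdim}{zdim}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
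\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A linearity criterion in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lubotzky characterized the finitely generated linear groups of characteristic zero by means of chains of normal subgroups whose quotients are finite $p$-groups of bounded rank. We prove a counterpart in characteristic $p$, answering a problem recorded by Segal. Rank is replaced by a commutator invariant, the \emph{alternating rank}. The criterion is applied to the group itself if it has no nontrivial abelian normal subgroup, and to its free product with $\Z$ in general. We show that no quotient-closed condition on the finite quotients of the group itself can cover every case. The proof rests on an intrinsic test for pro-$p$ groups: a finitely generated pro-$p$ group without nontrivial abelian normal subgroups is linear over a commutative pro-$p$ ring if and only if its alternating rank is finite.
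\end{abstract}

\maketitle

Let $\Gamma$ be a finitely generated group. Can one tell from its normal subgroups and commutators whether it is a group of matrices? In characteristic zero, Lubotzky \cite{Lub} showed in 1988 that one can. His criterion comes from the theory of Lazard and Lubotzky--Mann, which identifies the pro-$p$ groups that are linear over $\Z_p$ as those of finite rank \cite{DDMS}.

In characteristic $p$ the relevant completions are linear over rings such as $\F_p[[t_1,\dots,t_k]]$, and no invariant has been available to take the place of rank. This paper introduces one. It is defined by a single commutator relation, it is at most twice the rank, and it detects linearity up to a nilpotent normal subgroup. The results hold for every prime, including $2$ and $3$, and for coefficient rings of every Krull dimension.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

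\subsection{The question}
Let $p$ be a prime. A \emph{$p$-chain} in a group is a sequence $N_1\supseteq N_2\supseteq\cdots$ of normal subgroups of finite index, with trivial intersection, such that each $N_1/N_i$ is a $p$-group. Lubotzky's theorem says that a finitely generated group is linear over a field of characteristic zero if and only if, for some $p$, it has a $p$-chain in which the groups $N_1/N_i$ have bounded rank. Here the rank of a finite group is the least $r$ such that every subgroup has $r$ generators. Segal \cite[\S6.1]{Segal} records the open problem of establishing, or even formulating, an analogous characterization in positive characteristic.

There are two difficulties. The first is to find the invariant. The congruence subgroups of $\SL_2(\F_p[[t]])$ have infinite rank. They have layers of bounded order and satisfy $[N_i,N_j]\subseteq N_{i+j}$ and $N_i^p\subseteq N_{pi}$, but so does the standard filtration of the Nottingham group, which contains every finitely generated pro-$p$ group \cite{Camina}. We use the following notion.

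\begin{definition}\label{def:ark}
The \emph{alternating rank} $\ark(Q)$ of a finite group $Q$ is the least $m\ge1$ such that, for all $x,g_1,\dots,g_m\in Q$,
\[
\prod_{\sigma\in S_m}\bigl(g_\sigma\,x\,g_\sigma^{-1}\bigr)^{\sgn\sigma}\in[X,X].
\]
Here $g_\sigma=g_{\sigma(1)}\cdots g_{\sigma(m)}$ and $X$ is the normal closure of $x$. The alternating rank of a profinite group is the supremum of $\ark(Q)$ over its finite continuous quotients $Q$.
\end{definition}

The order of the factors is immaterial. Alternating rank does not increase on passing to quotients, and a nontrivial finite group of rank $r$ has alternating rank at most $2r$ (Section~\ref{sec:PI}).

The second difficulty is that a criterion of exactly Lubotzky's shape cannot exist.

\begin{theoremA}[Optimality. See Theorem~\ref{thm:opt}]\label{A}
There is no family of quotient-closed classes of finite groups with the following property: a finitely generated group is linear in characteristic $p$ if and only if it has a $p$-chain whose quotients $N_1/N_i$ all lie in one class of the family.
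\end{theoremA}

The counterexamples come from abelian normal subgroups. Call a group \emph{Fitting-free} if it has no nontrivial abelian normal subgroup. The free product $\Gamma*\Z$ is Fitting-free whenever $\Gamma\ne1$, and this gives a criterion that covers all groups.

\begin{theoremA}[Linearity criterion. See Theorem~\ref{thm:discrete} and Corollary~\ref{cor:free}]\label{B}
Let $\Gamma\neq1$ be a finitely generated group. Then $\Gamma$ is linear over a field of characteristic $p$ if and only if $\Gamma*\Z$ has a $p$-chain such that
\begin{enumerate}
\item[(i)] the groups $N_1/N_i$ have bounded alternating rank, and
\item[(ii)] their abelian normal subgroups have bounded exponent.
\end{enumerate}
If $\Gamma$ is Fitting-free, this remains true with $\Gamma$ in place of $\Gamma*\Z$. Moreover, $\Gamma$ is linear over some field if and only if, for some prime $p$, the group $\Gamma*\Z$ has a $p$-chain satisfying \textup{(i)}.
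\end{theoremA}

\subsection{History}

\subsubsection{Discrete groups}
Bou-Rabee and McReynolds \cite{BM} relate the linearity of hyperbolic groups, and more generally of uniformly malabelian groups, to the size of the finite simple quotients needed to detect an element of given word length. Koberda and Pengitore \cite{KP} extend this approach to automorphism groups. These criteria use the word metric and simple quotients, and do not concern $p$-quotients. In the negative direction, Jang \cite{Jang} shows that the profinite completion does not determine linearity. Our proof of Theorem~\ref{A} uses a classical construction of P.~Hall \cite{Hall}.

\subsubsection{Pro-$p$ groups}
Lubotzky and Shalev \cite{LS} studied analytic groups over general complete local rings and conjectured that nonabelian free pro-$p$ groups are not linear over them. This was proved over local fields by Barnea and Larsen \cite{BL}, and in degree two through work of Zubkov \cite{Zubkov}, Ben-Ezra and Zelmanov \cite{BZ}, and Lubotzky and Shusterman \cite{LSh}. The last paper announces a proof in all degrees. Jaikin-Zapirain \cite{JZ} showed that a linear just infinite pro-$p$ group is linear over $\Z_p$ or $\F_p[[t]]$. These results describe consequences of linearity. We need a property that also implies it.

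\subsubsection{Zariski-dense subgroups}
Vinberg \cite{Vinberg} showed that adjoint traces control the rings of definition of dense subgroups of semisimple groups. Pink \cite{Pink} determined the compact dense subgroups over local fields, including the exceptional behaviour in characteristics $2$ and $3$. In higher Krull dimension and for $\GL_2$ with $p$ odd, Bella\"iche \cite{Bel} and Conti, Lang and Medvedovsky \cite{CLM} found congruence subgroups inside such groups under residual hypotheses. We use two techniques from these works. We take congruence subgroups over a closed ring generated by adjoint traces \cite{Pink,CLM}, and we compare trace fields by twisting with field automorphisms \cite{Vinberg,CLM}.

\subsection{Main theorem for pro-$p$ groups}
A \emph{pro-$p$ ring} is an inverse limit of finite commutative rings of $p$-power order. A pro-$p$ group is \emph{linear} if it is a closed subgroup of $\GL_n(C)$ for some $n$ and some pro-$p$ ring $C$.

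\begin{theoremA}[See Theorems~\ref{thm:nec} and~\ref{thm:suff}]\label{C}
Let $G$ be a finitely generated pro-$p$ group.
\begin{enumerate}
\item If $G$ is linear, then $\ark(G)$ is finite.
\item If $\ark(G)$ is finite, then $G$ has a closed nilpotent normal subgroup with linear quotient.
\end{enumerate}
In particular, a Fitting-free $G$ is linear if and only if $\ark(G)<\infty$.
\end{theoremA}

Part (2) comes from the structure theory of rings with a polynomial identity. Most of the work is in part (1), because it concerns all quotients of $G$ and not just the congruence quotients. The steps are as follows.
\begin{enumerate}
\item An induction on the dimensions of the Zariski closure and of the trace ring reduces the problem to a dense subgroup $G$ of a simple adjoint group whose proper congruence quotients are already under control.
\item For a closed normal subgroup $N\ne1$, many scalars on the root spaces of the Lie algebra are induced by the ideal of $\Z_p[[G]]$ generated by $N-1$ (Proposition~\ref{prop:scalars}).
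\item These scalars make the leading terms of commutators into an ascending chain of submodules of a noetherian module. Once the chain stabilizes, successive approximation shows that a congruence subgroup of $G$ is central modulo $N$ (Theorem~\ref{thm:normal}).
\item Generic matrices make the resulting bounds independent of $N$.
\end{enumerate}
The argument gives no explicit bound for $\ark(G)$.

\subsection{Structure of the paper}
Section~\ref{sec:PI} gives background on standard identities, and Section~\ref{sec:opt} proves Theorem~\ref{A}. Sections~\ref{sec:bounded}--\ref{sec:normal} carry out the first three steps above. Section~\ref{sec:main} deduces Theorems~\ref{B} and~\ref{C}, and Section~\ref{sec:app} gives applications. Two auxiliary lemmas are proved in the appendix.

\subsection{Notation}
We write $[g,h]=ghg^{-1}h^{-1}$, and groups act on the left by conjugation. In a profinite group, generation is topological, commutator subgroups are closed, and $N^\ab=N/[N,N]$.

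A \emph{coefficient domain} is a complete noetherian local domain with finite residue field of characteristic $p$. Its maximal ideal is denoted $\m$. A domain that is finite over a coefficient domain is again one. The integral closure of a coefficient domain in a finite extension of its fraction field is finite over it. Ring isomorphisms between coefficient domains are homeomorphisms. Finitely generated modules carry their $\m$-adic topology, which is compact and compatible with passage to submodules.

\section{Standard identities and alternating rank}\label{sec:PI}

In this section we restate Definition~\ref{def:ark} in terms of modules and establish its permanence properties.

\subsection{Polynomial identities}
Let $s_m=\sum_{\sigma\in S_m}(\sgn\sigma)\,x_{\sigma(1)}\cdots x_{\sigma(m)}$ be the standard polynomial. Note that $s_{k+l}$ is a signed sum of products of a value of $s_k$ and a value of $s_l$. We use three classical results; see \cite[Chapter 6]{Rowen}, and \cite{Braun} for the nilpotence in (2).

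\begin{theorem}\label{thm:PI}\leavevmode
\begin{enumerate}
\item \textup{(Amitsur--Levitzki)} Matrices of size $n$ over a commutative ring satisfy $s_{2n}$.
\item \textup{(Posner, Procesi, Braun)} A finitely generated ring satisfying some $s_m$ has finitely many homomorphisms to matrix algebras over fields whose joint kernel is nilpotent.
\item \textup{(Shirshov)} Let $E$ be an algebra over a commutative ring $A$, generated by $a_1,\dots,a_d$ and satisfying $s_m$. If all words of length at most $m$ in the $a_i$ are integral over $A$, then $E$ is a finite $A$-module.
\end{enumerate}
\end{theorem}

Call a $G$-module $M$ \emph{PI} if the image of $\Z[G]$ in $\End(M)$ satisfies some $s_m$. By multilinearity it is enough to test group elements. Thus $\ark(Q)\le m$ if and only if $s_m$ vanishes on every abelian section $N/N_0$ with $N$ and $N_0$ normal in $Q$.

\begin{lemma}\label{lem:PImod}\leavevmode
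\begin{enumerate}
\item Submodules, quotients and extensions of PI modules are PI.
\item If $G$ acts linearly on a module with $r$ generators over a commutative ring, then $s_{2r}$ vanishes on it.
\item Let $G$ be a finitely generated pro-$p$ group and $G_0$ an open normal subgroup. A profinite $G$-module that is PI for $G_0$ is PI for $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the expansion of $s_{k+l}$. In (2), the endomorphism ring is a quotient of a subring of an $r\times r$ matrix ring.

For (3), take a dense finitely generated subgroup $D\subseteq G$, put $D_0=D\cap G_0$, and let $I\subseteq\Z[D_0]$ be the annihilator of the module. Then $I$ is stable under conjugation by $D$, and $\Z[D]/I\Z[D]$ embeds in a matrix ring over $\Z[D_0]/I$. By Theorem~\ref{thm:PI}(1,2), this matrix ring satisfies a standard identity modulo a nilpotent ideal, and hence satisfies one. The identity passes from $D$ to $G$ by continuity.
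\end{proof}

Part (2) shows that alternating rank is at most twice the rank. The next lemma shows that little is lost in passing from a $p$-group to its action on abelian normal subgroups.

\begin{lemma}\label{lem:kernel}
Let $(Q_i)$ be a family of finite $p$-quotients of a group $H$ that separates points, and let $M_i$ be a maximal abelian normal subgroup of $Q_i$. Let $U\subseteq H$ be a subgroup such that $(u_1-1)\cdots(u_k-1)$ kills every $M_i$ for all $u_1,\dots,u_k\in U$. Then $U$ is nilpotent.
\end{lemma}

\begin{proof}
The $k$th term $\gamma_k(U)$ of the lower central series is congruent to $1$ modulo the $k$th power of the augmentation ideal of $\Z[U]$. It therefore centralizes $M_i$. A maximal abelian normal subgroup of a finite $p$-group is its own centralizer, so $\gamma_k(U)$ maps into $M_i$. Hence $\gamma_{2k}(U)$ is trivial in every $Q_i$.
\end{proof}

\subsection{Tame groups}
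It is convenient to work first with a bound that may depend on the normal subgroup.

\begin{definition}
A finitely generated pro-$p$ group $G$ is \emph{tame} if $N^\ab$ is a PI module for every closed normal subgroup $N$.
\end{definition}

Quotients of tame groups are tame.

\begin{lemma}\label{lem:tame}
A finitely generated pro-$p$ group $G$ is tame in each of the following cases.
\begin{enumerate}
\item There is a closed normal subgroup $U$ such that $G/U$ is tame and $U$ has a finite series of normal subgroups of $G$ with abelian PI factors.
\item There are closed normal subgroups $U$ and $U'$ with $U\cap U'=1$ such that $G/U$ and $G/U'$ are tame.
\item Some open normal subgroup $U$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
For a closed normal subgroup $N$, consider the exact sequence
\[
(N\cap U)^\ab\longrightarrow N^\ab\longrightarrow (NU/U)^\ab\longrightarrow0.
\]
The right-hand term is PI in all three cases. In (1), the left-hand term has a finite filtration by subquotients of the given factors. In (2), the group $N\cap U$ maps isomorphically onto a normal subgroup of $G/U'$. In (3), apply Lemma~\ref{lem:PImod}(3).
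\end{proof}

\section{Optimality}\label{sec:opt}

Here we prove Theorem~\ref{A}. Let $\Gamma\subseteq\GL_3(\F_p(t))$ be generated by $\operatorname{diag}(1,t,1)$ and the elementary matrices $e_{12}(1)$ and $e_{23}(1)$. It contains the infinite elementary abelian central subgroup $C=\{e_{13}(a):a\in\F_p[t^{\pm1}]\}$.

\begin{theorem}\label{thm:opt}
For every $p$-chain $(N_i)$ in $\Gamma$ there is a normal subgroup $U$ such that $(N_iU/U)$ is a $p$-chain in $\Gamma/U$ and $\Gamma/U$ is not linear over any field.
\end{theorem}

\begin{proof}
The subgroups $C_i=C\cap N_i$ have finite index in $C$ and trivial intersection. So the set $I$ of indices with $C_i\ne C_{i+1}$ is infinite. Choose $c_i\in C_i\setminus C_{i+1}$ for $i\in I$, and for $S\subseteq I$ put
\[
U_S=\bigcap_j\,\langle c_i:i\in S\rangle N_j .
\]
Then $U_S$ is normal and $\bigcap_jU_SN_j=U_S$. A finite product $\prod c_i^{a_i}$ does not lie in $N_{l+1}$ if $l$ is the least index with $p\nmid a_l$. Hence $c_k\in U_S$ only if $k\in S$, and the subgroups $U_S$ are distinct.

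There are only countably many homomorphisms from $\Gamma$ to a given countable group. The groups $\Gamma/U_S$ therefore fall into uncountably many isomorphism classes. But there are only countably many finitely generated commutative rings, and so only countably many finitely generated linear groups, up to isomorphism.
\end{proof}

A family of classes as in Theorem~\ref{A} would accept some $p$-chain of $\Gamma$. It would then accept the induced chain of the nonlinear group $\Gamma/U$. This proves Theorem~\ref{A}.

\section{Bounded representations and trace rings}\label{sec:bounded}

Our induction changes the coefficient ring, so we need a class of representations that does not depend on a choice of free lattice. Throughout this section $G$ is a finitely generated pro-$p$ group, $\Lambda=\Z_p[[G]]$, and $\Omega$ is an algebraically closed field containing a coefficient domain $R$.

\subsection{The trace ring}

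\begin{definition}
A representation $\rho\colon G\to\GL_n(\Omega)$ is \emph{bounded over $R$} if it is a continuous map into a finitely generated $R$-submodule of $M_n(\Omega)$.
\end{definition}

In that case $R[\rho G]$ is a finite $R$-algebra, and $\rho$ extends to a continuous map $\Lambda\to R[\rho G]$. We write $P_\rho$ for its kernel. Polynomial maps send finitely generated $R$-modules continuously into finitely generated $R$-modules. Hence boundedness is preserved by conjugation and by composition with algebraic representations of the Zariski closure of $\rho(G)$. Let $\zdim\rho$ be the dimension of that closure.

If $\lambda$ is an eigenvalue of $\rho(g)$, then $R[\lambda]$ is a quotient of $R[\rho(g)]$. It is thus a coefficient domain in which $\lambda^{p^k}\to1$, so $\lambda\equiv1$ modulo its maximal ideal. Fix generators $g_1,\dots,g_d$ of $G$. Let $A_\rho$ be the closed ring generated by the coefficients of the polynomials $\det(X-\rho(w))^n$, where $w$ runs over the positive words of length at most $2n$ in the $g_i$. The closure is taken in a finite $R$-algebra containing the eigenvalues of these $\rho(w)$. The coefficients are congruent to integers, so $A_\rho$ is a quotient of a power series ring over $\Z_p$ in finitely many variables. It is therefore a coefficient domain. Let $\kappa(\rho)$ be its Krull dimension.

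\begin{lemma}\label{lem:trace}\leavevmode
\begin{enumerate}
\item The representation $\rho$ is bounded over $A_\rho$.
\item Let $\rho'$ be obtained from $\rho$ by changing the generators, restricting to an open subgroup, or composing with an algebraic representation of the Zariski closure that has finite kernel. Then $A_\rho$ and $A_{\rho'}$ generate a ring that is finite over each of them. In particular $\kappa(\rho')=\kappa(\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Shirshov's theorem, $A_\rho[\rho(g_1),\dots,\rho(g_d)]$ is a finite $A_\rho$-module. It is compact and maps continuously and injectively into a finite $R$-module, so this map is a closed embedding. The positive words are dense in $G$, and (1) follows.

For (2), we claim that every eigenvalue of either representation has a positive power that is a Laurent monomial in eigenvalues of the other. This is clear in the first two cases. In the third, let $D$ be the diagonalizable algebraic group generated by the semisimple part of $\rho(g)$. The weights of either representation generate a subgroup of finite index in the character group of $D$, which gives the claim. By (1), the finitely many topological generators of $A_{\rho'}$ are then integral over $A_\rho$. They generate a finite $A_\rho$-algebra, which is compact and so contains $A_{\rho'}$. The same holds with the roles reversed.
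\end{proof}

\subsection{The conductor}
Suppose that $\rho$ is irreducible. The finite-dimensional algebra $\Frac(A_\rho)[\rho G]$ spans $M_n(\Omega)$, so it is prime and hence simple. Its centre $K_\rho\subseteq\Omega$ is finite over $\Frac(A_\rho)$, and the algebra is a $K_\rho$-form of $M_n(\Omega)$. Thus the characteristic polynomials of its elements have coefficients in $K_\rho$, and $\rho$ can be realized over a finite extension of $K_\rho$. The formula $c=\tr(cb)/\tr(b)$, for $c$ central and $\tr(b)\ne0$, shows that $K_\rho$ is generated over $\Frac(A_\rho)$ by the traces $\tr\rho(g)$. Let $R_\rho$ be the integral closure of $A_\rho$ in $K_\rho$, and put $B_\rho=R_\rho[\rho G]$.

The next proof uses Razmyslov's device of absorbing traces into alternating polynomials; see \cite[Chapter 6]{Rowen}.

\begin{lemma}\label{lem:cond}
If $\rho$ is irreducible, then every nonzero ideal $I$ of the ring $\rho(\Lambda)$ contains $fB_\rho$ for some nonzero $f\in A_\rho$.
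\end{lemma}

\begin{proof}
The Capelli polynomial
\[
c(x_1,\dots,x_{n^2};y)=\sum_{\sigma}(\sgn\sigma)\,y_0x_{\sigma(1)}y_1\cdots x_{\sigma(n^2)}y_{n^2}
\]
is multilinear and is not an identity of $M_n(\Omega)$. So the closed additive span $C$ of its values on $\rho(\Lambda)$ is a nonzero ideal of $\rho(\Lambda)$. Since $c$ alternates in $n^2$ variables, for $a\in\rho(\Lambda)$ we have
\[
c\bigl((X-a)x_1,\dots,(X-a)x_{n^2};y\bigr)=\det(X-a)^n\,c(x_1,\dots,x_{n^2};y).
\]
Comparing coefficients of $X$ shows that $C$ is an $A_\rho$-module. Hence $CI\subseteq I$ is a nonzero ideal of $A_\rho[\rho G]$, and it spans the simple algebra $\Frac(A_\rho)[\rho G]$. Since $B_\rho$ is a finite $A_\rho$-submodule of this algebra, we can clear denominators.
\end{proof}

\subsection{Specialization}

\begin{lemma}\label{lem:spec}
Suppose that $R$ is normal and finite over $A_\rho$, and that the characteristic polynomials of all elements of $E=R[\rho G]$ have coefficients in $R$. Let $0\ne f\in R$. For each prime $\p$ minimal over $f$ there is a representation $\rho_\p$ of degree $n$, bounded over $R/\p$ and extending to $E$, such that
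\[
\zdim\rho_\p\le\zdim\rho\qquad\text{and}\qquad\kappa(\rho_\p)<\kappa(\rho).
\]
Some power of the joint kernel $I\subseteq E$ of the $\rho_\p$ lies in $fE$.
\end{lemma}

\begin{proof}
Choose a valuation ring $\cV$ of $\Omega$ dominating $R_\p$. The $\cV$-module $E\cV^n$ is finitely generated and torsion-free, hence free. Reducing it modulo the maximal ideal of $\cV$ gives $\rho_\p$.

If some monomials in the entries of $\rho_\p$ are linearly independent as functions on $G$, then so are their lifts. The affine Hilbert function of the Zariski closure therefore does not increase, which gives the first inequality. The second holds because $A_{\rho_\p}=A_\rho/(\p\cap A_\rho)$ and $\p\cap A_\rho\ne0$.

The characteristic polynomial of $b\in I$ is congruent to $X^n$ modulo the radical of $fR$, so $b$ is nilpotent modulo $fE$. A nil ideal of a noetherian ring is nilpotent.
\end{proof}

\section{Scalars in the adjoint representation}\label{sec:scalars}

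The goal of this section is Proposition~\ref{prop:scalars}. The following setting remains in force through Theorem~\ref{thm:normal}.

Let $\bG\subseteq\SL_n$ be a simple adjoint group, split over the prime field of $\Omega$, with Lie algebra $\g\subseteq M_n(\Omega)$. Let $G\subseteq\bG(\Omega)$ be a Zariski-dense finitely generated pro-$p$ group whose inclusion is bounded, with trace ring $A$. Assume that $\Omega$ is algebraic over $A$.

\subsection{Composition factors}
The root spaces of $\g$ are lines, and the Weyl group $W$ is transitive on the roots of each length. Hence the $\bG$-module $\g$ has one or two nontrivial composition factors. Call them $V_i$, with $V_1$ occurring below $V_2$ in a composition series. If there are two, then $\Omega$ has characteristic $p$, and the nonzero weights are the short roots $\Phi_s$ in one factor and the long roots $\Phi_\ell$ in the other. In that case we also label the factors by $s$ and $\ell$.

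The representations $\rho_i$ of $\bG$ on the $V_i$ are defined over the prime field. They are injective on $\bG(\Omega)$ and irreducible on $G$. Write $A_i$, $K_i$, $R_i$, $B_i$, $P_i$ for the objects attached to them in Section~\ref{sec:bounded}.

Call $h\in\bG(\Omega)$ \emph{very regular} if it is semisimple and its root values $\alpha(h)$ are distinct and different from $1$. This is a nonempty open condition. Each coset of the Frattini subgroup of $G$ is Zariski dense, so $G$ has a finite generating set $\mathcal H$ of very regular elements.

Let $K$ be a finite extension of $\Frac(A)$ containing the fields $K_i$, the matrix entries of $G$, and the root values of all $h\in\mathcal H$. Let $R$ be the integral closure of $A$ in $K$. By Lemma~\ref{lem:trace}, it is finite over each $R_i$. Let $B\subseteq M_n(K)$ be the endomorphism ring of the $R$-lattice $R[G]R^n$. It is a finite $R$-algebra that contains $G$ and spans $M_n(K)$. For $f\in R$ put
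\[
G(f)=G\cap(1+fB).
\]

\subsection{Twists}
In this subsection there are two factors. We must allow for the possibility that they are exchanged by a field automorphism, as happens for groups of Suzuki and Ree type.

\begin{lemma}\label{lem:twist}
Let $\sigma\in\Aut(\Omega)$ satisfy $\sigma(\tr\rho_i(g))=\tr\rho_j(g)$ for all $g\in G$.
\begin{enumerate}
\item If $i=j$, then $\sigma$ fixes the characteristic polynomials of $\rho_s(g)$ and $\rho_\ell(g)$ for all $g\in G$.
\item If $(i,j)=(s,\ell)$, then $p\le3$, and $\sigma^2$ raises the coefficients of the characteristic polynomial of each $\rho_s(g)$ to the $p$th power.
\end{enumerate}
\end{lemma}

\begin{proof}
Irreducible representations with the same trace are isomorphic. So there is a linear isomorphism $c$ with $c\rho_i(\sigma g)c^{-1}=\rho_j(g)$ for $g\in G$. By density, $c\rho_i(\bG)c^{-1}=\rho_j(\bG)$. We obtain an automorphism $\psi$ of $\bG(\Omega)$ defined by $\rho_j(\psi x)=c\rho_i(x)c^{-1}$. Since $\rho_i$ and $\rho_j$ are bijective morphisms onto their images, $\psi$ preserves Jordan decompositions and permutes the maximal tori. After multiplying $c$ by an element of $\rho_j(\bG)$, we may assume that $\psi$ preserves the split maximal torus $T$. Then $\psi(\sigma g)$ is conjugate to $g$ for each $g\in G$.

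A bijective isogeny of tori induces an isomorphism of character groups after $p$ is inverted. So there is an automorphism $u$ of $X(T)[1/p]$ with $\chi(\psi t)=(u\chi)(t)$. It normalizes $W$, which acts absolutely irreducibly. Hence $u$ is a similitude that permutes the root lines. It also maps the weights of $V_j$ onto those of $V_i$. If the semisimple part of $g\in G$ is conjugate to $t\in T$, then $\psi(\sigma t)\in Wt$. For $O=\Phi_s$ or $O=\Phi_\ell$ we therefore have an equality of multisets
\begin{equation}\label{eq:multi}
\{\alpha(t)\}_{\alpha\in O}=\bigl\{\sigma\bigl((u\alpha)(t)\bigr)\bigr\}_{\alpha\in O}.
\end{equation}

If $i=j$, then $u$ preserves the roots of one length. It is thus an isometry and preserves the roots of the other length too. Now \eqref{eq:multi} gives (1).

In case (2) we have $u\Phi_\ell=\Phi_s$, and so $u\Phi_s=q^{-1}\Phi_\ell$, where $q\in\{2,3\}$ is the ratio of the squared root lengths. Since $\det u$ is a unit of $\Z[1/p]$, we get $q=p$. By \eqref{eq:multi}, $\sigma$ sends the short root values of $t$ to the long ones, and the long ones to the $p$th powers of the short ones.
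\end{proof}

\begin{corollary}\label{cor:insep}
Every element of $R_1$ has a $p$-power in $R_2$, and conversely.
\end{corollary}

\begin{proof}
Let $\sigma\in\Aut(\Omega/K_2)$. By Lemma~\ref{lem:twist}(1), it fixes the characteristic polynomials of $\rho_1$. It is $R_2$-linear, hence continuous on finite $R_2$-algebras, so it fixes $A_1$ and therefore $K_1$. Thus every element of $R_1$ has a $p$-power in $K_2$. That power is integral over $R_2$, so it lies in $R_2$.
\end{proof}

\begin{lemma}\label{lem:cases}
Suppose that $G(f)\ne1$ for every nonzero $f\in R$. Then one of the following holds.
\begin{enumerate}
\item[(I)] Neither of $P_1$ and $P_2$ contains the other.
\item[(II)] We have $p\le3$, and there is a ring isomorphism $\theta\colon B_s\to B_\ell$ with $\theta\rho_s=\rho_\ell$ on $\Lambda$ and $\theta(R_s)=R_\ell$. If both $a$ and $\theta(a)$ lie in $R_s$, then $\theta(\theta(a))=a^p$.
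\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $P_i\subsetneq P_j$. By Lemma~\ref{lem:cond}, $\rho_i(P_j)\supseteq aB_i$ for some nonzero $a\in R_i$. If $g\in G$ and $\rho_i(g)-1\in aB_i$, then $g-1\in P_j$, so $g=1$.

Now $\rho_i(g)-1$ is given by polynomials without constant term in the entries of $g-1$. For $0\ne f\in R_i$ and $g\in G(f)$, the element $f^{-1}(\rho_i(g)-1)$ therefore lies in a finite $R$-module independent of $f$ and $g$. It also lies in $K_iB_i$. The intersection of these two modules is finite over $R_i$, so it is contained in $b^{-1}B_i$ for some nonzero $b\in R_i$. Hence $G(ab)=1$, contrary to the hypothesis.

It remains to treat $P_1=P_2$. Then $\rho_s(\Lambda)\cong\rho_\ell(\Lambda)$. By Lemma~\ref{lem:cond}, inverting the nonzero central elements gives an isomorphism $\theta\colon K_sB_s\to K_\ell B_\ell$. The same lemma shows that $x\in K_i$ lies in $R_i$ if and only if there is a nonzero central $c$ with $cx^k\in\rho_i(\Lambda)$ for all $k\ge0$. Hence $\theta(R_s)=R_\ell$ and $\theta(B_s)=B_\ell$.

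Extend $\theta|_{K_s}$ to $\sigma\in\Aut(\Omega)$. As $\theta$ respects reduced traces, Lemma~\ref{lem:twist}(2) applies. The map $\sigma$ carries $R$ isomorphically onto a finite $R_\ell$-algebra, so it is continuous on $R$. Thus $\sigma^2$ is continuous on $R_s$. It follows that $\sigma^2$ is the $p$th power map on $A_s$ and on the traces of $\rho_s$, and hence on $K_s$.
\end{proof}

\subsection{Producing the scalars}
Assume that $G(f)\ne1$ for all nonzero $f\in R$. Define a noetherian subring $Z\subseteq\prod_iR_i$ by
\[
Z=\begin{cases}
R_1&\text{if there is one factor},\\
R_1\times R_2&\text{in case (I)},\\
\text{the graph of }\theta\colon R_s\to R_\ell&\text{in case (II)}.
\end{cases}
\]
It surjects onto each $R_i$. We write $\zeta_i$ for the coordinates of $\zeta\in Z$, and call $\zeta$ \emph{regular} if they are all nonzero.

The algebra $\Lambda$ acts $K$-linearly on $M_n(K)$ by conjugation. Fix $h\in\mathcal H$ and put $\partial=1-h\in\Lambda$. Let $\g^+\subseteq M_n(K)$ be the sum of the root spaces of $h$. Then $\partial$ is invertible on $\g^+$ and kills the Lie algebra of the torus containing $h$. Write $\g^+=\bigoplus_i\g_i$, where $\g_i$ is the sum of the root spaces for the roots occurring in $V_i$. Let $\zeta\in Z$ act on $\g_i$ as multiplication by $\zeta_i$.

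\begin{proposition}\label{prop:scalars}
Let $N\ne1$ be a closed normal subgroup of $G$, let $\fa\subseteq\Lambda$ be the closed ideal generated by $N-1$, and let $0\ne\delta\in R$. There are a regular $z\in Z$ and a nonzero $f\in\delta\m$ with the following properties.
\begin{enumerate}
\item In $R$, the element $f$ divides each $z_i$, and $z_i^k$ divides $f^j$ whenever $4j\ge7k$.
\item For each $\zeta\in zZ$ there is $\lambda\in\fa$ such that $\partial\lambda$ acts on $\g^+$ as $\zeta$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: scalars on the composition factors.}
The image of $\fa$ in $\prod_i\End(V_i)$ contains $cZ[G]$ for some regular $c\in Z$. With one factor, or in case (II), this is Lemma~\ref{lem:cond} applied to $\rho_1(\fa)\ne0$. In case (I), apply that lemma to the nonzero ideals $\rho_1(\fa P_2)$ and $\rho_2(\fa P_1)$.

Let $\fb$ be the image of $\partial\fa\partial$ in $\End_K(\g^+)$. It is closed under sums and products, and under composition with $h$ on either side. Its elements preserve $\g_1$, and their diagonal blocks are determined by their actions on the $V_i$. The inverse of $\partial^2$ on $\g^+$ is a polynomial in $h$ over the total ring of fractions of $Z$. Clearing denominators, we find a regular $w\in Z$ such that, for every $\zeta\in wZ$, the set $\fb$ contains an operator
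\[
b_\zeta=\begin{pmatrix}\zeta_1&\nu_\zeta\\0&\zeta_2\end{pmatrix},\qquad\nu_\zeta\colon\g_2\to\g_1 .
\]
With one factor this just says $\zeta\in\fb$, and Step 2 is not needed.

\emph{Step 2: removing the corner.}
Let $\fr$ be the additive group of maps $\nu\colon\g_2\to\g_1$ with $\left(\begin{smallmatrix}0&\nu\\0&0\end{smallmatrix}\right)\in\fb$. Multiplying by $b_\zeta$ on the left or right shows that $\fr$ is stable under $w_1R_1$ and $w_2R_2$. It is also stable under the operator $D\nu=h\nu-\nu h$. Taking the commutator of $h$ with $b_\zeta$ shows that $D\nu_\zeta\in\fr$.

Since $h$ is very regular, $D$ is invertible. So $D^{-1}$ is a polynomial in $D$ over $K_i$ for each $i$. Clearing denominators again, we find a regular $w'\in wZ$ such that
\[
w'_iR_i\,\nu_\zeta\subseteq\fr\qquad(i=1,2;\ \zeta\in wZ).
\]
For $\zeta\in w'Z$, the product $b_{w'}b_\zeta$ has diagonal $w'\zeta$ and corner $w'_1\nu_\zeta+\zeta_2\nu_{w'}$, which lies in $\fr$. Hence $w'\zeta\in\fb$.

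In all cases we now have a regular $w''\in Z$ with $w''Z\subseteq\fb$. Property (2) holds for every $z\in w''Z$.

\emph{Step 3: choosing $z$.}
By integrality, and by Corollary~\ref{cor:insep} if there are two factors, there is a nonzero $u\in\delta\m$ that lies in every $R_i$ and is divisible in $R$ by every $w''_i$. Since $R\cap K_i=R_i$, divisibility between elements of $R_i$ is the same in $R$ as in $R_i$. With one factor, or in case (I), let $f$ and all the coordinates of $z$ equal $u$.

In case (II), replace $u$ by a $p$-power so that $v=\theta(u)$ also lies in $R_s$. Put
\[
f=z_s=u^7v^4,\qquad z_\ell=\theta(f)=u^{4p}v^7 .
\]
Then $z\in w''Z$. Since $p\in\{2,3\}$, we have $7\le4p\le49/4$, and (1) follows by comparing exponents.
\end{proof}

\section{Normal subgroups}\label{sec:normal}

We now use the scalars to control arbitrary closed normal subgroups, and deduce that bounded representations have tame images.

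\subsection{Successive approximation}

\begin{theorem}\label{thm:normal}
In the setting of Section~\ref{sec:scalars}, for every closed normal subgroup $N\ne1$ of $G$ there is a nonzero $f\in R$ with $[G(f),G]\subseteq N$.
\end{theorem}

\begin{proof}
We may assume that $G(f)\neq1$ for all $f\ne0$. It is enough to find, for each $h\in\mathcal H$, a nonzero $f_h$ such that $[g,h]\in N$ for all $g\in G(f_h)$. The product of the $f_h$ then works. Fix $h$ and put
\[
Y=\{[g,h]:g\in G\}.
\]
The group $N$ acts on $Y$ by $x*[g,h]=[xg,h]$, that is, by $x*y=xyhx^{-1}h^{-1}$. Clearly $x*y\in Ny$. If $x,y\in G(a)$, then
\begin{equation}\label{eq:star}
x*y-1\equiv(y-1)+\partial(x-1)\pmod{a^2B}.
\end{equation}

\emph{Step 1: a filtration of $Y$.}
Choose a $K$-subspace $\g'$ with $M_n(K)=\g^+\oplus\g'$. Let $\cL$ be the $R$-span of a basis of $M_n(K)$ made up of bases of the $\g_i$ and of $\g'$. Let $Z$ act on $\g'$ through its first coordinate, so that $\cL$ is a finite $Z$-module.

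The set $Y$ lies in the translate by $h^{-1}$ of the conjugacy class of $h$ in $\bG$. This variety is smooth of dimension $\dim\g^+$. Its tangent space at $1$ contains $\partial\g=\g^+\otimes_K\Omega$, and hence equals it. So for $y\in Y$, the $\g'$-component of $y-1$ is given by fixed polynomials in $y-1$ with no constant or linear terms. Applying a $K$-linear retraction $\Omega\to K$, we may take their coefficients in $K$. Thus there is a nonzero $\delta\in R$ with $\delta\cL\subseteq B$ and $\delta B\subseteq\cL$, and such that for $a\in R$,
\begin{equation}\label{eq:tangent}
y\in Y,\ \ y-1\in a\cL\quad\Longrightarrow\quad y-1\in\g^++\delta^{-1}a^2\cL .
\end{equation}
Take $z$ and $f$ from Proposition~\ref{prop:scalars}, and put
\[
Y_k=\{y\in Y:y-1\in z^k\cL\}.
\]
Since $z^k\cL\subseteq f^k\cL\subseteq f^{k-1}B$, we have $Y_k\subseteq G(f^{k-1})$. From now on let $k\ge26$. Then $4(2k-3)\ge7(k+2)$, so
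\begin{equation}\label{eq:error}
f^{2k-1}\cL\subseteq f^{2k-2}B\subseteq f^{2k-3}\cL\subseteq z^{k+2}\cL .
\end{equation}

\emph{Step 2: corrections from $N$.}
We claim that for $y\in Y_k$ and $\zeta\in Z$ there is $x\in N\cap G(f^{k-1})$ with
\begin{equation}\label{eq:corr}
\partial(x-1)\equiv z\zeta\,(y-1)\pmod{z^{k+2}\cL}.
\end{equation}
Choose $\lambda\in\fa$ such that $\partial\lambda$ acts as $z\zeta$ on $\g^+$. The map $g\mapsto g-1$ identifies $G(f^{k-1})/G(f^{2k-2})$ with a closed $\Lambda$-submodule of $f^{k-1}B/f^{2k-2}B$. The group $N$ acts trivially on the quotient of this module by the image of $N\cap G(f^{k-1})$, so $\fa$ kills that quotient. Hence some $x\in N\cap G(f^{k-1})$ satisfies
\[
x-1\equiv\lambda(y-1)\pmod{f^{2k-2}B}.
\]
By \eqref{eq:tangent}, $y-1\in\g^++f^{2k-1}\cL$. Now $\Lambda$ preserves $B$ and $Z$ preserves $\cL$, so \eqref{eq:corr} follows from \eqref{eq:error}.

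\emph{Step 3: the leading terms stabilize.}
Let $M_k$ be the $Z$-submodule of $\cL/z\cL$ generated by the elements $z^{-k}(y-1)$ with $y\in Y_k$. Given $y\in Y_k$, take $x$ as in \eqref{eq:corr} with $\zeta=1$. By \eqref{eq:star} and \eqref{eq:error}, the element $y'=x*1$ of $Y$ satisfies
\[
y'-1\equiv z(y-1)\pmod{z^{k+2}\cL}.
\]
So $y'\in Y_{k+1}$, and it defines the same element of $\cL/z\cL$ as $y$. Hence $M_k\subseteq M_{k+1}$. The module $\cL/z\cL$ is noetherian, so there is $k_0\ge26$ with $M_k=M_{k+1}$ for all $k\ge k_0$.

\emph{Step 4: iteration.}
Let $k\ge k_0$ and $y\in Y_{k+1}$. Since $M_{k+1}=M_k$, there are finitely many $y_j\in Y_k$ and $\zeta^{(j)}\in Z$ with
\[
y-1\equiv\sum_jz\zeta^{(j)}(y_j-1)\pmod{z^{k+2}\cL}.
\]
Take $x_j$ as in \eqref{eq:corr} for each pair $(y_j,\zeta^{(j)})$, and put $x=\prod_jx_j^{-1}$. By \eqref{eq:star} and \eqref{eq:error}, $x*y\in Y_{k+2}$.

Repeating this, we see that the coset $Ny$ of any $y\in Y_{k_0+1}$ meets $G(f^j)$ for every $j$. As $f\in\m$ and $N$ is closed, $y\in N$. Finally, for large $j$ we have $[g,h]\in Y_{k_0+1}$ for all $g\in G(f^j)$, so we can take $f_h=f^j$.
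\end{proof}

\subsection{Bounded images are tame}

\begin{lemma}\label{lem:dev}
Let $\rho$ be a bounded representation whose image is not tame. Then some open subgroup of the image has connected Zariski closure $\bH$ and has non-tame image in a simple adjoint quotient of $\bH$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tame}(3), we may assume that the Zariski closure $\bH$ of the image is connected. Let $\bG_1,\dots,\bG_r$ be the simple factors of its adjoint semisimple quotient. The kernel of $\bH(\Omega)\to\prod_i\bG_i(\Omega)$ is central modulo the unipotent radical. Let $J$ be the radical of the matrix algebra spanned by $\bH$. The unipotent radical lies in $1+J$, and its intersections with the groups $1+J^k$ form a finite series whose factors embed in the modules $J^k/J^{k+1}$. All these factors are PI. By Lemma~\ref{lem:tame}(1,2), the image in some $\bG_i$ is not tame.
\end{proof}

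\begin{theorem}\label{thm:tame}
The image of a bounded representation of a finitely generated pro-$p$ group is tame.
\end{theorem}

\begin{proof}
Otherwise choose a counterexample $\rho$, over any coefficient domain, for which $(\zdim\rho,\kappa(\rho))$ is lexicographically least. The simple quotient given by Lemma~\ref{lem:dev} has dimension $\zdim\rho$ by minimality. By Lemma~\ref{lem:trace}, passing to it does not change $\kappa$. So we may assume that $\rho$ is the inclusion of a dense subgroup $G$ in a simple adjoint group.

A nontrivial irreducible algebraic representation $\rho'$ of that group is faithful on $G$. It is bounded over $A_{\rho'}$ and can be realized over the algebraic closure of $\Frac(A_{\rho'})$. Applying Lemma~\ref{lem:dev} once more over this field, we reach the setting of Section~\ref{sec:scalars} with the same pair of invariants.

We claim that $G/G(f)$ is tame for every nonzero $f\in R$. Apply Lemma~\ref{lem:spec} to $E=R[G]\subseteq M_n(K)$. Each $\rho_\p(G)$ is tame by minimality, so the image of $G$ in $(E/I)^\times$ is tame by Lemma~\ref{lem:tame}(2). The finite $R$-modules $I^k/I^{k+1}$ are PI. By Lemma~\ref{lem:tame}(1), the image of $G$ in $(E/I^k)^\times$ is tame for every $k$. For large $k$ we have $I^k\subseteq fB$, and the claim follows.

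Now let $N\ne1$ be a closed normal subgroup of $G$. It is Zariski dense, so $[N,N]\ne1$. By Theorem~\ref{thm:normal}, the group $G/[N,N]$ is a central extension of a quotient of some $G/G(f)$. It is therefore tame, and $N^\ab$ is PI. Thus $G$ is tame, a contradiction.
\end{proof}

\section{Main linearity results}\label{sec:main}

We treat pro-$p$ groups first and then discrete groups.

\subsection{Pro-$p$ groups}
Both directions use generic matrices, following Zubkov \cite{Zubkov}. Let $F_d$ be the free pro-$p$ group of rank $d$. Define
\[
\pi_{d,n}\colon F_d\longrightarrow\GL_n\bigl(\Z_p[[x^{(k)}_{ij}]]\bigr)
\]
by sending the $k$th generator to $1+(x^{(k)}_{ij})_{i,j}$. This is a bounded representation.

\begin{theorem}\label{thm:nec}
A finitely generated linear pro-$p$ group has finite alternating rank.
\end{theorem}

\begin{proof}
Let $G\subseteq\GL_n(C)$, where $C$ is a pro-$p$ ring. The image of $G$ over each finite residue field of $C$ is unipotent. It has bounded class, exponent and number of generators, and hence bounded order. Since $G$ has only finitely many open subgroups of each index, the joint kernel $G_0$ of these reductions is open. For $g\in G_0$, the entries of $g-1$ are nilpotent in every finite continuous quotient of $C$. They can therefore be substituted into power series.

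Let $g_1,\dots,g_d$ generate $G_0$. Let $U$ be the image of $\pi_{d+1,n}$, and let $X$ be the closed normal closure of its last generator. By Theorem~\ref{thm:tame}, some $s_m$ vanishes on $X^\ab$. For any $x\in G_0$, substitution gives a surjection $U\to G_0$ sending the generators to $g_1,\dots,g_d,x$. It maps $X$ onto the closed normal closure of $x$. Hence $\ark(G_0)\le m$.

Let $M=N/N_0$ be an abelian normal section of a finite quotient of $G$, and let $\bar G_0$ be the image of $G_0$ in that quotient. The image $M_0$ of $N\cap\bar G_0$ in $M$ is an abelian normal section of $\bar G_0$, and $G_0$ acts trivially on $M/M_0$. So $s_{m+2}$ vanishes on $M$ as a $G_0$-module. Applying Lemma~\ref{lem:PImod}(3) to the product of all such $M$ shows that $\ark(G)$ is finite.
\end{proof}

\begin{theorem}\label{thm:suff}
Let $G$ be a finitely generated pro-$p$ group with a separating family of finite quotients $Q_i$ of bounded alternating rank. Then $G$ has a closed nilpotent normal subgroup with linear quotient.
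\end{theorem}

\begin{proof}
Write $G$ as a quotient of $F_d$. Identify $\Lambda=\Z_p[[F_d]]$ with $\Z_p\langle\!\langle X_1,\dots,X_d\rangle\!\rangle$, the generators of $F_d$ being the $1+X_k$. Let $M_i$ be a maximal abelian normal subgroup of $Q_i$, and let $J\subseteq\Lambda$ be the annihilator of $\prod_iM_i$. Then $J$ is closed and $\Lambda/J$ satisfies a standard identity.

Let $T_n\subseteq\Z\langle X_1,\dots,X_d\rangle$ be the ideal of polynomials vanishing on generic $n\times n$ matrices. Theorem~\ref{thm:PI}(2), applied to the image of $\Z\langle X_1,\dots,X_d\rangle$ in $\Lambda/J$, shows that $J$ contains a power of $T_n$ for some $n$. Comparing homogeneous components shows that the kernel of $\pi_{d,n}$ on $\Lambda$ is the closure of $T_n$. Passing to composition factors, we obtain irreducible bounded representations $\rho_1,\dots,\rho_k$ of $F_d$, not necessarily distinct, with
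\begin{equation}\label{eq:prod}
P_{\rho_1}\cdots P_{\rho_k}\subseteq J.
\end{equation}

Call the pair $(\deg\rho,\kappa(\rho))$ the \emph{size} of $\rho$, and order sizes lexicographically. Suppose that $P_{\rho_j}\not\supseteq J$ for some $j$. By Lemma~\ref{lem:cond}, $\rho_j(J)$ contains $fB_{\rho_j}$ for some $f\ne0$. Lemma~\ref{lem:spec}, with $R=R_{\rho_j}$, then shows that $P_{\rho_j}+J$ contains a product, possibly empty, of ideals $P_{\rho'}$. Here the $\rho'$ are composition factors of specializations of $\rho_j$. Each has smaller degree than $\rho_j$, or the same degree and smaller $\kappa$. Substituting this product for $P_{\rho_j}$ preserves \eqref{eq:prod}.

Each such step replaces one size by finitely many smaller ones, so the process terminates. We may therefore assume that every $P_{\rho_j}$ contains $J$. Then each $\rho_j$ factors through $G$. Their joint kernel $U\subseteq G$ is nilpotent by \eqref{eq:prod} and Lemma~\ref{lem:kernel}. Each $\rho_j(G)$ is linear by Lemma~\ref{lem:integral}, and a finite product of pro-$p$ rings is a pro-$p$ ring. So $G/U$ is linear.
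\end{proof}

A Fitting-free group has no nontrivial nilpotent normal subgroup, so Theorem~\ref{C} follows.

\subsection{Discrete groups}
A normal subgroup of finite index in a Fitting-free group is Fitting-free. Indeed, the finitely many conjugates of one of its abelian normal subgroups generate a nilpotent normal subgroup of the whole group.

\begin{theorem}\label{thm:discrete}
A finitely generated Fitting-free group $H$ is linear over a field of characteristic $p$ if and only if it has a $p$-chain satisfying conditions \textup{(i)} and \textup{(ii)} of Theorem~\ref{B}.
\end{theorem}

\begin{proof}
Suppose that $(N_i)$ is such a chain. Let $M_i$ be a maximal abelian normal subgroup of $N_1/N_i$, and let $E$ be the image of $\Z[N_1]$ in $\End(\prod_iM_i)$. This ring is finitely generated, and by (i) it satisfies a standard identity. Theorem~\ref{thm:PI}(2) gives finitely many homomorphisms $E\to M_{n_j}(\Omega_j)$, with the $\Omega_j$ fields, whose joint kernel is nilpotent. By Lemma~\ref{lem:kernel}, the kernel of
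\begin{equation}\label{eq:embed}
N_1\longrightarrow\prod_j\GL_{n_j}(\Omega_j)
\end{equation}
is nilpotent, and hence trivial. By (ii), $p$ is nilpotent in $E$. So all the $\Omega_j$ have characteristic $p$, and they embed in a common field. Inducing from $N_1$ gives a faithful representation of $H$.

Conversely, suppose that $H\subseteq\GL_n(\Omega)$, with $\Omega$ algebraically closed of characteristic $p$, and let $\bH$ be its Zariski closure. The largest solvable normal subgroup of $\bH$ is closed and meets $H$ trivially. Passing to the quotient, we may assume that $\bH(\Omega)$ is Fitting-free. Choose a finitely generated domain $A\subseteq\Omega$ with $H\subseteq\GL_n(A)$, and a maximal ideal $\m$ of $A$. The groups
\[
N_i=H\cap\bigl(1+M_n(\m^i)\bigr)
\]
form a $p$-chain. Each $N_1/N_i$ is a quotient of the closure of $N_1$ in $\GL_n(\widehat A_\m)$, so Theorem~\ref{thm:nec} gives (i).

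For (ii), let $\bH_1$ be the Zariski closure of $N_1$. It is Fitting-free. An element $x\in\bH_1(\Omega)$ that commutes with $gxg^{-1}$ for all $g\in N_1$ commutes with all its conjugates in $\bH_1$, so $x=1$. By the Nullstellensatz, there are $c\ge1$ and $0\ne\delta\in A$ with the following property. For every $x\in N_1$ and every entry $\xi$ of $x-1$, the element $\delta\xi^c$ lies in the ideal of $A$ generated by the entries of the matrices
\[
x(gxg^{-1})-(gxg^{-1})x\qquad(g\in N_1).
\]
By the Artin--Rees lemma, there is $a$ such that $\delta A\cap\m^i\subseteq\delta\m^{i-a}$ for all $i\ge a$.

Suppose that the image of $x$ lies in an abelian normal subgroup of $N_1/N_i$. Then $\delta\xi^c\in\m^i$ for every entry $\xi$ of $x-1$. As $\xi\in\m$, it follows that $\xi^{c+a}\in\m^i$. Let $q\ge n^2(c+a)$ be a power of $p$. Then $x^q-1=(x-1)^q$ lies in $M_n(\m^i)$. Since $q$ is independent of $x$ and $i$, condition (ii) holds.
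\end{proof}

\begin{corollary}\label{cor:free}
Let $\Gamma\ne1$ be finitely generated. Then $\Gamma$ is linear in characteristic $p$ if and only if $\Gamma*\Z$ has a $p$-chain satisfying \textup{(i)} and \textup{(ii)}. It is linear over some field if and only if, for some $p$, the group $\Gamma*\Z$ has a $p$-chain satisfying \textup{(i)}.
\end{corollary}

\begin{proof}
By a theorem of Nisnevich \cite{Nis}, the free product of two groups that are linear in the same characteristic is linear in that characteristic; see also \cite[Chapter 2]{Wehr}. So $\Gamma$ is linear in a given characteristic if and only if $\Gamma*\Z$ is. The latter group is Fitting-free by Lemma~\ref{lem:freeprod}, and the first statement follows from Theorem~\ref{thm:discrete}.

For the second statement, the construction of a chain satisfying (i) in the preceding proof works in any characteristic, with $p$ the characteristic of $A/\m$. Conversely, condition (i) alone makes \eqref{eq:embed} injective. By Lemma~\ref{lem:freeprod}, any two nontrivial normal subgroups of $N_1$ meet nontrivially. So one component of \eqref{eq:embed} is already injective.
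\end{proof}

This completes the proof of Theorem~\ref{B}.

\section{Applications}\label{sec:app}

For just infinite groups, Theorem~\ref{C} needs no hypothesis on abelian normal subgroups and involves only two coefficient rings.

\begin{corollary}
A just infinite pro-$p$ group is linear over $\Z_p$ or $\F_p[[t]]$ if and only if it has finite alternating rank.
\end{corollary}

\begin{proof}
Such a group $G$ is finitely generated, so one direction is Theorem~\ref{thm:nec}. Suppose that $\ark(G)$ is finite. The nilpotent normal subgroup in Theorem~\ref{thm:suff} is open or trivial. If it is open, then $G$ has finite rank and is linear over $\Z_p$ \cite{DDMS}. If it is trivial, then $G$ is linear over a pro-$p$ ring. By the theorem of Jaikin-Zapirain \cite{JZ}, a just infinite pro-$p$ group that is linear over a commutative profinite ring is linear over $\Z_p$ or $\F_p[[t]]$.
\end{proof}

\begin{remark}
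For every finite quotient $P$ of $F_2$, the wreath product $\F_p[P]\rtimes P$ is a quotient of $F_3$. Since $\F_p[[F_2]]$ satisfies no standard identity, $\ark(F_3)$ is infinite. Theorem~\ref{thm:nec} therefore implies the nonlinearity of nonabelian free pro-$p$ groups conjectured in \cite{LS}. A proof of that conjecture is announced in \cite{LSh}, and we claim no priority for it. Our arguments use continuity throughout, so they do not decide whether a free pro-$p$ group is linear as an abstract group.
\end{remark}

\appendix
\section{Two auxiliary lemmas}

Both statements are standard in substance. We include proofs in the form used above.

\begin{lemma}\label{lem:integral}
The image of an irreducible bounded representation $\rho$ is a linear pro-$p$ group.
\end{lemma}

\begin{proof}
We may assume that $\rho$ takes values in $\GL_n(K)$, where $K=\Frac(R)$ and $R$ is finite over $R_\rho$. Let $v_1,\dots,v_r$ generate the $R$-module $L=R[\rho G]R^n$, and let $\cV$ be a valuation ring of $K$ dominating $R$. After renumbering, $v_1,\dots,v_n$ is a basis of the free $\cV$-module $\cV L$. Let $R'\subseteq\cV$ be the $R$-algebra generated by the coordinates of all the $v_j$ in this basis. Then $R'L$ is free and $G$-stable, so $\rho(G)\subseteq\GL_n(R')$ in this basis.

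Since $\m R'\ne R'$, some maximal ideal $\m'$ of $R'$ contains $\m$. Its residue field is finite, so the $\m'$-adic completion $C$ of the noetherian domain $R'$ is a pro-$p$ ring containing $R'$. The entries of $\rho$ lie in a finite $R$-submodule of $R'$, which maps continuously to $C$. Thus $\rho(G)$ embeds continuously in $\GL_n(C)$.
\end{proof}

\begin{lemma}\label{lem:freeprod}
Let $\Gamma\ne1$, and let $\Delta$ have finite index in $\Gamma*\Z$. Then two nontrivial normal subgroups of $\Delta$ never commute elementwise.
\end{lemma}

\begin{proof}
The group $\Delta$ is not cyclic and meets the factor $\Z$ nontrivially. By the Kurosh subgroup theorem, $\Delta=\Delta_1*\langle t\rangle$ with $\Delta_1\ne1$ and $t$ of infinite order. Free factors are malnormal, so the two normal subgroups contain elements $a$ and $b$ outside $\langle t\rangle$. For large $k$, the normal form in a free product shows that $[a,t^kbt^{-k}]\ne1$.
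\end{proof}

\end{document}
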